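\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rat}{\mathrm{Rat}}
\newcommand{\bif}{\mathrm{bif}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\sumr}{\sideset{}{'}\sum}

\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}

\begin{document}

\title{Strong bifurcation loci of full Lebesgue density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The support of the bifurcation measure $\mu_\bif$ of the moduli space of degree $d$ rational maps is known to have full Hausdorff dimension, and even positive volume. We prove that, at $\mu_\bif$-almost every point, the proportion of the ball of radius $r$ which is not in the support is $r^{2+o(1)}$. We also find the exact exponent at every Misiurewicz map whose Julia set is the sphere. More generally, every summable map whose Julia set is the sphere, and in particular every such Collet--Eckmann map, is a Lebesgue density point of the support.
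\end{abstract}

\maketitle

\section{Introduction}

The bifurcation locus of the space $\rat_d$ of rational maps of degree $d\geq2$ is nowhere dense \cite{MSS}, and yet it has positive volume \cite{Rees}. It contains the strong bifurcation locus, where all the critical points bifurcate independently. Gauthier \cite{Gauthier} proved that this smaller set has maximal Hausdorff dimension near each of its points. Astorg, Gauthier, Mihalache and Vigny \cite{AGMV} then proved that it has positive volume near each of its points. In this paper we determine how much of a small ball it actually fills.

Let $L(f)$ be the Lyapunov exponent of the maximal entropy measure of $f$ and let $T_\bif:=dd^cL$. The current $T_\bif^{2d-2}$ induces the \emph{bifurcation measure} $\mu_\bif$ of Bassanelli and Berteloot \cite{BB} on the moduli space $\mathcal M_d$. Let $\cS:=\supp(T_\bif^{2d-2})$ be the preimage of $\supp(\mu_\bif)$ in $\rat_d$, and set, in a chart centered at $f$,
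\[\vartheta_f(r):=\frac{\Vol\big(\B(f,r)\setminus\cS\big)}{\Vol\big(\B(f,r)\big)}.\]
Near $f$, the space $\rat_d$ is the product of an orbifold chart of $\mathcal M_d$ by an open subset of $\mathrm{Aut}(\p^1)$, and $\cS$ is invariant under conjugacy. The statements below are therefore unchanged if $\vartheta_f$ is defined with $\supp(\mu_\bif)$ in a chart of $\mathcal M_d$. Here is the main result.

\begin{tm}\label{main}
For $\mu_\bif$-almost every $[f]\in\mathcal M_d$,
\[\lim_{r\to0}\frac{\log\vartheta_f(r)}{\log r}=2.\]
In particular, $\mu_\bif$-almost every point is a Lebesgue density point of $\supp(\mu_\bif)$.
\end{tm}

A set of full measure is dense in the support, so both the maximality of the dimension and the positivity of the volume follow at once.

Theorem \ref{main} comes from a result on individual maps. Assume that the Julia set $\J_f$ is $\p^1$. We call a critical point $c$ \emph{terminal} if none of the points $f^n(c)$, $n\geq1$, belongs to the critical set $C(f)$. Every critical orbit contains a terminal point. We say that $f$ is
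\begin{itemize}
\item \emph{summable} if $\sum_n|(f^n)'(f(c))|^{-1}<\infty$,
\item \emph{Collet--Eckmann} if $\liminf_n\frac1n\log|(f^n)'(f(c))|>0$,
\item \emph{slowly recurrent} if $\frac1n\log\dist(f^n(c),C(f))\to0$,
\end{itemize}
for every terminal $c$. Let $\ell=\ell(f)\geq2$ be the largest local degree of an iterate of $f$. It is finite, and it equals $2$ if the critical points are simple and terminal.

\begin{tm}\label{density}
Let $f\in\rat_d$ be such that $\J_f=\p^1$.
\begin{enumerate}
\item If $f$ is summable, then $\vartheta_f(r)\to0$ as $r\to0$.
\item If $f$ is Collet--Eckmann, then $\vartheta_f(r)=O(r^\alpha)$ for some $\alpha>0$.
\item If $f$ is Collet--Eckmann and slowly recurrent, then $\vartheta_f(r)=r^{\frac2{\ell-1}+o(1)}$.
\end{enumerate}
\end{tm}

Multiple critical points, critical relations and flexible Latt\`es maps are allowed. Item (3) applies to all the $(2d-2)$-Misiurewicz maps of \cite{Gauthier}.

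The positive volume set of \cite{AGMV} is built near strictly postcritically finite maps with simple critical points, which Aspenberg \cite{Asp1} had shown to be density points of the set of Collet--Eckmann maps. Aspenberg \cite{Asp2} extended the latter property to slowly recurrent Collet--Eckmann maps, among maps with the same critical multiplicities. For interval maps, Gao and Shen \cite{GaoShen} obtained it under the summability condition. These three papers do not deal with $\supp(\mu_\bif)$, and we know of no earlier determination of the rate, even for the whole bifurcation locus.

Item (1) also answers a question of \cite{AGMV}, namely whether every Collet--Eckmann map with $C(f)\subset\J_f$ is approximated by hyperbolic maps.

\begin{cor}\label{hyp}
Every summable map with $\J_f=\p^1$ belongs to $\cS$. It is therefore a limit of hyperbolic maps, and a limit of strictly postcritically finite maps.
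\end{cor}

Let us describe the proof. Section \ref{sectrans} establishes the transversality of summable critical orbits. Levin \cite{Levin} and Astorg \cite{Astorg} proved it under an assumption on $\omega$-limit sets or on invariant line fields. We follow their use of Thurston's contraction principle, and we avoid this assumption by an entropy argument.

Section \ref{secbc} gives a finite time version of Rivera-Letelier's backward contraction \cite{RL}, by means of Przytycki's shrinking neighborhoods \cite{Prz}. It lets us describe a critical orbit through its first entries into a geometric sequence of neighborhoods of the critical set.

In Section \ref{secvol}, we exclude the parameters for which these entries come too early. The comparison of parameter and dynamical planes is in the spirit of \cite{Tsujii,GaoShen}. The exponent $2/(\ell-1)$ comes from a covering argument with one step for each neighborhood. In Section \ref{seccrit}, we show that the remaining parameters are limits of Misiurewicz maps to which the criterion of \cite{Gauthier} applies. This gives the upper bounds in Theorem \ref{density}. The lower bound is proved in Section \ref{seclow}.

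Section \ref{sectyp} is independent of Sections \ref{sectrans} to \ref{seclow}. It contains the following result which, together with item (3) above, yields Theorem \ref{main}.

\begin{tm}\label{typical}
For $\mu_\bif$-almost every $[f]$, one has $\J_f=\p^1$ and $\ell(f)=2$, and $f$ is Collet--Eckmann and slowly recurrent.
\end{tm}

For unicritical polynomials, the almost sure Collet--Eckmann property is due to Graczyk and \'Swi\c atek \cite{GSw} and Smirnov \cite{Smirnov}. Dujardin and Favre \cite{DF} proved its topological version for all polynomials. De Th\'elin, Gauthier and Vigny \cite{DGV} treated the trace measure of the current of one critical point, and Ji and Xie \cite{JX} studied recurrence in one-parameter families.

Our results concern rational maps only. They say nothing about the volume of the support in polynomial families, a problem which includes that of the area of the boundary of the Mandelbrot set.

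\subsection{Notation}
\begin{itemize}
\item[-] Distances and norms of derivatives on $\p^1$ are spherical, and $\D(x,s)$ is a spherical disc. We write $\D_u:=\{z\in\C:|z|<u\}$ and $\D:=\D_1$.
\item[-] In Sections \ref{secframe} to \ref{seclow}, $f$ is a summable map with $\J_f=\p^1$. The coefficients give an affine chart $\lambda\mapsto f_\lambda$ of $\rat_d$ with $f_0=f$, and $g$ denotes a map close enough to $f$.
\item[-] In these sections, $C$ is a large constant which depends only on $f$ and may change from line to line. We write $a\lesssim b$ if $a\leq Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$.
\end{itemize}

\section{The framework}\label{secframe}

\subsection{Bifurcation currents}
Every map of $\cS$ is a limit of hyperbolic maps \cite{BB} and of strictly postcritically finite maps \cite{BE}. In particular, it has no attracting cycle. We shall also use Theorems 6.1 and 6.2 of \cite{Gauthier}:

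\begin{tm}[Gauthier]\label{crit}
In a holomorphic family with marked critical points $c_1,\dots,c_{2d-2}$, let $T_j$ be the bifurcation current of $c_j$.
\begin{enumerate}
\item One has $T_\bif^{2d-2}=(2d-2)!\,T_1\wedge\dots\wedge T_{2d-2}$.
\item Assume that the points $z_j:=f_{\lambda_1}^{k_0}(c_j(\lambda_1))$ lie in a compact hyperbolic set of $f_{\lambda_1}$, and let $z_j(\lambda)$ be their dynamical holomorphic motions. If the equations $f_\lambda^{k_0}(c_j(\lambda))=z_j(\lambda)$ define a set of pure codimension $2d-2$ near $\lambda_1$, then $\lambda_1\in\supp(T_\bif^{2d-2})$.
\end{enumerate}
\end{tm}

\subsection{Terminal values and returns}\label{secterm}
For $\hat c\in C(f)$, let $m(\hat c)\geq1$ be such that $f^{m(\hat c)-1}(\hat c)$ is terminal, and let $m:=\max m(\hat c)$. A critical point $c$ of $g$ is close to a unique $\hat c\in C(f)$. We set
\[m(c):=m(\hat c),\qquad w(c):=g^{m(c)}(c),\qquad V_g:=\{w(c):c\in C(g)\}.\]
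Thus $V_f$ is the set of images of the terminal points. If $g=f_\lambda$, then $\dist(f(c),f(\hat c))\lesssim|f'(c)|\lesssim\|\lambda\|$, so that
\begin{equation}\label{lipV}
\dist\big(w(c),f^{m(\hat c)}(\hat c)\big)\lesssim\|\lambda\|.
\end{equation}

Let $U$ be a union of small discs centered at the terminal points, whose closure contains no other point of $f^{-1}(V_f)$. Let $U'$ be a small neighborhood of $\{f^i(\hat c):\hat c\in C(f),\ 1\leq i<m(\hat c)\}$, a finite set which is disjoint from $V_f$. If all critical points are terminal, then $m=1$ and $U'=\emptyset$. By continuity, the following holds when $s_0>0$ is small enough.
\begin{enumerate}
\item[(a)] For $j\leq2m$, the components of the preimage under $g^j$ of a disc of radius $s\leq s_0$ are topological discs, on which $g^j$ has degree at most $\ell$. Their diameters tend to $0$ with $s$, uniformly.
\item[(b)] Let $Y$ be a connected set which meets $U$ and whose image under $g$ is within $2s_0$ of $V_g$. Then $Y$ lies in a fixed compact subset of $U$. Moreover, if $g^j(c)\in Y$ with $c\in C(g)$ and $j<2m$, then $j=m(c)-1$.
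\item[(c)] The $2s_0$-neighborhood of $V_g$ does not meet $U'$, and an orbit starting in $U'$ leaves $U'$ in less than $m$ steps.
\end{enumerate}

To an orbit $x_i=g^i(x_0)$ we associate $D_i:=|(g^i)'(x_0)|$ and, for $i\geq1$,
\[e_i:=\dist(x_i,V_g)\ \text{ if }x_{i-1}\in U,\qquad e_i:=1\ \text{ otherwise.}\]
We denote by $W_n(s)$ the component of $g^{-n}(\D(x_n,s))$ which contains $x_0$. The time $i$ is \emph{regular} if $x_i\notin U'$, and $\sum'$ denotes a sum restricted to regular times.

\subsection{Distortion estimates}
We say that a univalent map $\varphi:\D\to\p^1$ is \emph{tame} if some iterate $g^j$, $j\geq0$, sends $\varphi(\D)$ into a disc of radius $s_0$. Fix two repelling cycles of $f$ of period at least $2$. Such a disc misses the continuation of one of them, so $\varphi$ omits two points at definite distance from each other. Koebe's theorems therefore hold for tame maps in the spherical metric, with uniform constants.

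Namely, on $\D_{3/4}$ one has $|\varphi'|\asymp|\varphi'(0)|$ and $\dist(\varphi(z),\varphi(z'))\asymp|\varphi'(0)||z-z'|$. The image of a subdisc of center $z$ and radius $u$ contains a disc of center $\varphi(z)$ and radius $\asymp u|\varphi'(0)|$. Moreover, the growth theorem with base point $z$ gives
\begin{equation}\label{growth}
\diam\varphi\big(\D_{1/2}\cup[0,z]\big)\lesssim\frac{|\varphi'(z)|}{1-|z|},\qquad z\in\D.
\end{equation}

\begin{lm}\label{blaschke}
Let $s\leq s_0$ and let $b:\D\to\D(x,s)$ be proper of degree at most $\ell$, with $b(0)=x$. Set $M(u):=\max_{|z|\leq u}\dist(b(z),x)$. For $0<u\leq u'\leq1/2$:
\begin{enumerate}
\item $M(1/2)\asymp s$ and $u'/u\lesssim M(u')/M(u)\lesssim(u'/u)^\ell$;
\item for $y\in\p^1$ and $A\geq1$, the set $\{|z|\leq u:\dist(b(z),y)\leq M(u)/A\}$ is covered by $\ell$ discs of radius $CA^{-1/\ell}u$;
\item if $u$ is small, the component of $b^{-1}(\D(x,M(u)))$ containing $0$ lies between $\D_u$ and $\D_{Cu}$.
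\end{enumerate}
\end{lm}

\begin{proof}
If $y\in\D(x,3s/4)$ has preimages $a_i$, writing $b$ as a Blaschke product gives $\dist(b(z),y)\asymp s\prod|z-a_i|$ for $|z|\leq1/2$. The maximum of this quantity for $|z|\leq u$ is comparable to $s\prod\max(u,|a_i|)$. Taking $y=x$ gives (1).

In (2) we may assume that $A\geq4$ and that the set is not empty, so that $y\in\D(x,3s/4)$. If $|z|\leq u$, $\epsilon\leq1$ and $|z-a_i|\geq\epsilon u$ for all $i$, then $|z-a_i|\geq\frac\epsilon2\max(u,|a_i|)$. Hence $\dist(b(z),y)\gtrsim\epsilon^\ell M(u)$, which proves (2).

By (2), a path from $0$ to $\{|z|=u'\}$ contains a point where $\dist(b(z),x)\gtrsim M(u')$. With (1), this gives (3).
\end{proof}

\section{Transversality}\label{sectrans}

The tangent space $T_f\rat_d$ is the space of holomorphic sections of $f^*T\p^1$. For a terminal point $c$ and a continuous section $\sigma$ of this bundle, set
\[\tau_c(\sigma):=\sum_{k\geq0}\big(Df^k(f(c))\big)^{-1}\sigma(f^k(c))\in T_{f(c)}\p^1.\]

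\begin{prop}\label{trans}
None of the forms $\tau_c$ vanishes identically on $T_f\rat_d$. If $f$ is not a flexible Latt\`es map, they are linearly independent on this space.
\end{prop}

\begin{proof}
Assume that $\tau:=\sum_ca_c\circ\tau_c$ vanishes on $T_f\rat_d$, where $a_c\in T^*_{f(c)}\p^1$ and $a_{c_0}\neq0$. We view $\tau$ as a finite atomic measure. As the points $c$ are terminal, its atom at $c_0$ is $a_{c_0}$.

By Serre duality, there is a section $p$ of $T^*\p^1\otimes f^*T^*\p^1$ such that $\int p\,\bar\partial\sigma=\tau(\sigma)$ for all smooth $\sigma$. Locally, $p$ is the Cauchy transform of $\tau$ plus a holomorphic function. So $p$ is integrable and, in a chart, $\epsilon\,p(c_0+\epsilon z)$ converges in $L^1(\D)$ to a non-zero multiple of $1/z$ as $\epsilon\to0$. Thus $c_0$ is a Lebesgue density point of $A:=\{p\neq0\}$.

Consider the integrable quadratic differential $q:=p\cdot Df$. For a smooth vector field $X$, a shift of the index in the series gives $\tau(Df\cdot X)=\tau(X\circ f)$. This reads $\int q\,\bar\partial X=\int(f_*q)\,\bar\partial X$. Hence $q-f_*q$ is holomorphic on $\p^1$, that is, $f_*q=q$. Since $|f_*q|\leq f_*|q|$ and both sides have the same mass, equality holds. Therefore $|q|$ is an invariant measure, $f(A)\subset A$ up to a null set, and $\bar q/|q|$ extends by pull-back from $A$ to an invariant line field.

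Since the critical point $c_0$ is a density point of $A$, the map $f$ is not invertible modulo $|q|$-null sets. The measure $|q|$ thus has positive entropy. By Ruelle's inequality, a set of positive measure of its ergodic components have positive Lyapunov exponent. For such a component, almost every point is conical: it has arbitrarily small neighborhoods which are mapped univalently by iterates of $f$ onto discs of a fixed radius (see \cite{PU} for these three facts). As $|q|$ is absolutely continuous, the line field is almost continuous and non-zero at some conical point. Then $f$ is a flexible Latt\`es map (see \cite{McMullen}, Lemma 3.16 and the proof of Theorem 3.17).

Finally, assume that $f$ is a flexible Latt\`es map and that only $a_{c_0}$ is non-zero. Then $q$ is holomorphic outside the orbit of $f(c_0)$. This orbit has at most two points, since a map $z\mapsto az+b$ with $a\in\mathbb Z$ and $2b=0$ acts on the $2$-torsion of a torus as a constant or as an involution. This is absurd, because a non-zero integrable meromorphic quadratic differential has at least four poles.
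\end{proof}

\section{Backward contraction in finite time}\label{secbc}

\subsection{Shrinking neighborhoods}

\begin{lm}\label{shrink}
Let $(x_i)$ be a $g$-orbit, $q\leq n$ and $s\leq s_0$. Let $\varphi$ be univalent on $\D$, with $\varphi(0)=x_q$ and $g^{n-q}(\varphi(\D))\subset\D(x_n,s)$. For $0\leq i\leq q$, let $\varphi_i$ be the lift given by $g^{q-i}\circ\varphi_i=\varphi$ and $\varphi_i(0)=x_i$. Assume that it is defined on $\D$ for $i\geq q-m$. Set
\[\Theta:=\sum|(g^{n-k})'(w)|^{-1},\]
where the sum is over the pairs $(w,k)$ with $w\in V_g$, $1\leq k<q$ and $g^{q-k}(w)\in\varphi(\D)$. If $C\Theta s\leq s_0$, then one of the following holds:
\begin{enumerate}
\item $\varphi_0$ is defined on $\D_{1/2}$;
\item for some $1\leq k<q$, the lift $\varphi_k$ is defined on $\D_{1/2}$, $\diam\varphi_k(\D_{1/4})\lesssim\Theta s$ and $e_k\lesssim\Theta s$.
\end{enumerate}
\end{lm}

\begin{proof}
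Let $r_i\in[0,3/4]$ be maximal such that $\varphi_i$ is defined on $\D_{r_i}$. Then $r_i\leq r_{i+1}$, and the lifts are univalent. If $r_i<r_{i+1}$, then $i<q-m$, and there is $z_i$ with $|z_i|=r_i$ such that $\varphi_i$ tends to a critical point $c$ along $[0,z_i]$. We attach to $i$ the pair $(w,k):=(w(c),i+m(c))$. As $w=\varphi_k(z_i)$, this pair occurs in $\Theta$. It is attached to at most $m$ indices $i$.

Assume that $r_0<1/2$. The increments of $\max(r_i,1/2)$ add up to $1/4$. So there is $i$ with $r_{i+1}>1/2$ and
\[r_{i+1}-r_i\geq\big(4m\Theta\,|(g^{n-k})'(w)|\big)^{-1}.\]
Cauchy's inequality for $g^{n-q}\circ\varphi$ gives $|(g^{n-k})'(w)|\,|\varphi_k'(z_i)|\lesssim s$. Applying \eqref{growth} to $\varphi_k$ on $\D_{r_{i+1}}$, we get
\[\diam\varphi_k\big(\D_{1/4}\cup[0,z_i]\big)\lesssim\Theta s.\]
The arc $\varphi_{k-1}([0,z_i])$ joins $x_{k-1}$ to $g^{m(c)-1}(c)\in U$. By (b), $x_{k-1}\in U$, so $e_k\lesssim\Theta s$.
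\end{proof}

\begin{lm}\label{expand}
For every $\delta>0$, there are $C_\delta>0$, $\theta_\delta<1$ and a neighborhood of $f$ with the following property. For $g$ in this neighborhood, if $e_1,\dots,e_n>\delta$ and $n$ is regular, then $D_n^{-1}\leq C_\delta\theta_\delta^n$.
\end{lm}

\begin{proof}
If $x_i$ is very close to $\hat c\in C(f)$ for some $i<n$, then either $i+m(\hat c)\leq n$ and $e_{i+m(\hat c)}\leq\delta$, or $x_n\in U'$. So $x_0,\dots,x_{n-1}$ stay at distance at least $\epsilon=\epsilon(\delta)$ from $C(f)$. By compactness, it suffices to show that $f$ is uniformly expanding on the set $X$ of points whose whole $f$-orbit has this property.

Apply Lemma \ref{shrink} to an $f$-orbit in $X$, with $q=n$ and $\varphi(\D)=\D(x_n,s)$. Here $\Theta\lesssim1$, by summability. If $s$ is small in terms of $\epsilon$, the assumptions hold and case (2) is impossible. So $f^n$ maps a disc of radius $\asymp s/D_n$ into $\D(x_n,s)$. As $\J_f=\p^1$, this forces $D_n\to\infty$ uniformly on $X$.
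\end{proof}

\subsection{Backward contraction}
We now choose the following constants, in this order:
\begin{itemize}
\item a large number $Q$, then $K$ large in terms of $Q$, then $\eta>0$ small in terms of $K$;
\item an integer $N\geq2m$ such that $\sum_{i>N}|(f^i)'(v)|^{-1}\leq\eta/4$ for all $v\in V_f$;
\item a number $\delta_0\leq s_0/K^2$ so small that, for $g$ close to $f$, every orbit with $\dist(x_0,V_g)\leq\delta_0$ satisfies $e_1,\dots,e_N>K^2\delta_0$.
\end{itemize}
The neighborhood of $f$ is chosen last, and the constants $C$ depend on none of these choices. We say that $g$ satisfies $(H_n)$ if the orbit of every $w\in V_g$ satisfies
\begin{equation}\tag{$H_n$}
\sumr_{N<i\leq n}D_i^{-1}\leq\eta.
\end{equation}
By (c), every time $i$ is followed by a regular time $i'<i+m$, and $D_{i'}\lesssim D_i$. So $(H_{n-1})$ implies that these orbits satisfy
\begin{equation}\label{allsum}
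\sum_{N<i\leq n-m}D_i^{-1}\lesssim\eta\quad\text{and}\quad\sum_{i\leq n-m}D_i^{-1}\lesssim1.
\end{equation}

\begin{prop}\label{bc}
Assume $(H_n)$, with $n\geq1$, and let $\delta\leq\delta_0$. If an orbit satisfies $\dist(x_0,V_g)\leq\delta$ and $e_n\leq2K\delta$, then $\diam W_n(2K\delta)\leq\delta/2$.
\end{prop}

\begin{proof}
We argue by induction on $n$, noting that $n>N$. Let $s:=AK\delta$, where $A$ is a large constant depending only on $f$, and let $q:=n-m$. Let $\varphi$ be a Riemann map of $g^q(W_n(s))$ with $\varphi(0)=x_q$. By (b), the next $m$ pull-backs contain no critical point. By Lemma \ref{blaschke}, the set $Y:=\varphi^{-1}(g^q(W_n(2K\delta)))$ lies in $\D_{CA^{-1/\ell}}\subset\D_{1/4}$.

For a pair $(w,k)$ occurring in $\Theta$, the orbit of $w$ satisfies $e_{n-k}\leq K^2\delta$. Its time $n-k$ is then regular and larger than $N$. Hence $\Theta\lesssim\eta$, so that $C\Theta s\leq\delta$, and Lemma \ref{shrink} applies.

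In case (2), we have $e_k\leq\delta$ and $W_n(2K\delta)\subset W_k(2K\delta)$. We conclude by induction.

In case (1), the set $W_n(2K\delta)=\varphi_0(Y)$ has diameter $\lesssim A^{-1/\ell}|\varphi_0'(0)|$, so it suffices to show that $|\varphi_0'(0)|\lesssim\delta$. Let $w\in V_g$ be within $\delta$ of $x_0$. If $w\notin\varphi_0(\D_{1/4})$, this follows from Koebe's theorem. Otherwise $n$ is regular for $w$, and $|\varphi_0'(0)|\lesssim s\,|(g^n)'(w)|^{-1}\leq\eta s\leq\delta$.
\end{proof}

\begin{lm}[First entry]\label{entry}
Assume $(H_{n-1})$ and let $\delta\leq\delta_0$. Consider an orbit with $e_n\leq\delta$ and $e_i\geq\delta$ for $1\leq i<n$. Then $W_n(K\delta)$ is simply connected and $g^{\max(n-m,0)}$ is univalent on it. Let $\varphi$ be a Riemann map of this domain with $\varphi(0)=x_0$. Then Lemma \ref{blaschke} applies to $b:=g^n\circ\varphi$, and:
\begin{enumerate}
\item if $M(u)=Q\delta$, then $u\lesssim(Q/K)^{1/\ell}$ and $\diam W_n(Q\delta)\asymp u|\varphi'(0)|$;
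\item $\diam W_n(s)\lesssim(s/s')^{1/\ell}\diam W_n(s')$ for $s\leq s'\leq K\delta$;
\item if $e_n>0$, then $g^n$ is univalent on $W_n(e_n)$ and $D_n^{-1}\lesssim\diam W_n(e_n)/e_n$.
\end{enumerate}
\end{lm}

\begin{proof}
Write $W:=W_n(K\delta)$. Assume that $g^i(W)$ contains a critical point $c$ for some $i<n-m$, and let $k:=i+m(c)<n$. Proposition \ref{bc}, applied to the orbit of $w(c)\in g^k(W)$, gives $\diam g^k(W)\leq\delta/2$. By (b), $g^{k-1}(W)\subset U$. Hence $e_k\leq\delta/2$, a contradiction.

With (a), this proves the first assertions, and Lemma \ref{blaschke} gives (1) and (2). By (b), all the critical values of $g^n|_W$ belong to $V_g$, whence (3).
\end{proof}

\subsection{Decomposition of an orbit}
Set $\delta_k:=\delta_0Q^{-k}$. To an orbit we associate
\[n_k:=\inf\{n\geq1:e_n\leq\delta_k\}\quad\text{and}\quad R_k:=\diam W_{n_k}(Q\delta_k),\]
with $R_k:=0$ if $n_k=\infty$. Let $J_n$ be the set of $k$ such that $n_k\leq n$ and $n_k<n_{k+1}$. For such $k$, one has $e_{n_k}>\delta_{k+1}$. By Lemma \ref{expand}, there is $S_0\geq1$, depending on $\delta_0$, such that $\sum'_{i<n_0}D_i^{-1}\leq S_0$ for every orbit.

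\begin{prop}\label{levels}
Assume $(H_{n-1})$. There is a constant $\kappa\asymp Q^{-1/\ell}$ such that, for every orbit:
\begin{enumerate}
\item $R_{k+1}\leq\kappa R_k$ if $n_{k+1}\leq n$;
\item $D_{n_k}^{-1}\lesssim R_k/\delta_{k+1}$ if $k\in J_n$;
\item if $k\in J_n$, the sum of $D_i^{-1}$ over the regular times $i\leq n$ of $[n_k,n_{k+1})$ is at most $2S_0D_{n_k}^{-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $W_{n_{k+1}}(\delta_k)\subset W_{n_k}(\delta_k)$. This is trivial if $n_k=n_{k+1}$, and otherwise it follows from Proposition \ref{bc} applied to the orbit of $x_{n_k}$. Thus (1) and (2) follow from Lemma \ref{entry}.

For (3), it suffices to prove the following claim and to apply it to the orbit of $x_{n_k}$: \emph{if $p<n$, $\dist(x_0,V_g)\leq\delta_k$ and $e_1,\dots,e_p>\delta_{k+1}$, then $\sum'_{i\leq p}D_i^{-1}\leq2S_0$.} We use induction on $p$, for all $k$ at once. Cutting the orbit at the times $n_j$, $j\in J_p\subset[0,k]$, we get
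\[\sumr_{i\leq p}D_i^{-1}\leq S_0+2S_0\sum_{j\in J_p}D_{n_j}^{-1}.\]
Let $j\in J_p$. Proposition \ref{bc} gives $\diam W_{n_j}(K\delta_j)\leq\delta_j$, so $D_{n_j}^{-1}\lesssim QK^{-1/\ell}$ by Lemma \ref{entry}.

Next, let $w\in V_g$ be within $\delta_k$ of $x_0$. If $w\in W_{n_j}(e_{n_j}/2)$, then $D_{n_j}\asymp|(g^{n_j})'(w)|$, and $n_j>N$ is regular for $w$. Otherwise, Koebe's theorem gives $D_{n_j}^{-1}\lesssim\delta_k/e_{n_j}\leq Q^{j+1-k}$. Therefore
\[\sum_{j\in J_p}D_{n_j}^{-1}\lesssim\eta+\sum_{j\leq k}\min\big(QK^{-1/\ell},Q^{j+1-k}\big)\lesssim\eta+QK^{-1/(2\ell)}.\]
By the choice of $K$ and $\eta$, the left-hand side is at most $1/2$.
\end{proof}

\section{Local volume estimates in $\rat_d$}\label{secvol}

\subsection{The transfer map}

\begin{lm}\label{perturb}
Let $(x_i)$ be an orbit of $g=f_\lambda$. Let $\varphi:\D\to\p^1$ be holomorphic, with $\varphi(0)=x_0$, and assume that $g^q\circ\varphi$ is univalent and tame. Set $\rho:=|\varphi'(0)|$ and $S:=\sum_{i=0}^qD_i^{-1}$. For $\|\lambda'-\lambda\|\leq\rho/(CS)$, there is $h_{\lambda'}:\D_{1/2}\to\D$, holomorphic in both variables, such that
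\[f_{\lambda'}^q\circ\varphi=g^q\circ\varphi\circ h_{\lambda'}\quad\text{and}\quad|h_{\lambda'}-\mathrm{id}|\lesssim S\|\lambda'-\lambda\|/\rho.\]
\end{lm}

\begin{proof}
We solve $f_{\lambda'}^i\circ\varphi=g^i\circ\varphi\circ h_i$ inductively, with $h_0=\mathrm{id}$. The maps $f_{\lambda'}\circ g^i\circ\varphi\circ h_i$ and $g^{i+1}\circ\varphi\circ h_i$ are $C\|\lambda'-\lambda\|$-close. As long as $|h_i|\leq2/3$, Koebe's theorem for $g^{i+1}\circ\varphi$ shows that $h_{i+1}$ exists and that $|h_{i+1}-h_i|\lesssim\|\lambda'-\lambda\|/(\rho D_{i+1})$. It remains to add up these inequalities.
\end{proof}

By Proposition \ref{trans}, we may fix a unit vector $\nu$ such that $\tau_c(\nu)\neq0$ for every terminal $c$. Let $r$ be small and let $\lambda_0\perp\nu$ with $\|\lambda_0\|\leq r$. We work in the family
\[g_t:=f_{\lambda_0+t\nu},\qquad t\in\D_r,\]
and all our estimates are uniform in $\lambda_0$. The critical points of $g_t$ are algebraic functions of $t$ of bounded degree. We cut $\D_r$ along the horizontal lines through their branch points. This gives a bounded number of convex open sets on which they are holomorphic.

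Let $\Delta\subset\D_r$ be a convex open set with this property, let $c(t)$ be a critical point and let $w(t):=w(c(t))$. The point $g_t^{m(c)-1}(c(t))$ is close to a terminal point $c_0$ of $f$, and $w(t)$ is close to $v:=f(c_0)$. Since $g_t'(c(t))=0$, the derivative $c'(t)$ does not occur in $w'(t)$. As $f'(c_0)=0$, the chain rule gives
\begin{equation}\label{speed}
w'(t)=\partial_\nu f(c_0)+o(1)\quad\text{as }r\to0.
\end{equation}

\begin{lm}\label{transfer}
In Lemma \ref{perturb}, take either $(\lambda,x_0)=(0,v)$, or $(\lambda,x_0)=(\lambda_0+t\nu,w(t))$ with $t\in\Delta$. Assume that $q\geq N$ and $\sum_{N<i\leq q}D_i^{-1}\lesssim\eta$. On the set of $t'\in\Delta$ such that $\lambda':=\lambda_0+t'\nu$ satisfies $\|\lambda'-\lambda\|\leq\rho/C$, the \emph{transfer map} $\zeta(t'):=h_{\lambda'}(\varphi^{-1}(w(t')))$ satisfies
\[g_{t'}^q(w(t'))=g^q(\varphi(\zeta(t'))),\qquad|\zeta(t')|\lesssim\frac{\|\lambda'-\lambda\|}\rho,\qquad|\zeta(t')-\zeta(t'')|\asymp\frac{|t'-t''|}\rho.\]
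\end{lm}

\begin{proof}
Here $S\lesssim1$, and the first two assertions follow from \eqref{lipV} and \eqref{speed}. We differentiate the relation which defines $h$ at $(\lambda,0)$ and use Cauchy's inequalities. In a chart at $v$, this gives
\[\varphi'(0)\zeta'(t')=w'(t')+\sum_{i=1}^q\big(Dg^i(x_0)\big)^{-1}\partial_\nu f_\lambda(x_{i-1})+O\big(\|\lambda'-\lambda\|/\rho\big).\]
The first two terms add up to $\tau_{c_0}(\nu)+O(\eta)+o(1)$. So $\varphi'(0)\zeta'$ stays within $|\tau_{c_0}(\nu)|/2$ of $\tau_{c_0}(\nu)$ on a convex set, which proves the last assertion.
\end{proof}

\subsection{Good parameters}
We say that $\delta_*=\delta_{k_*}$ is \emph{admissible} for $r$ if, along the $f$-orbit of every $v\in V_f$,
\begin{equation}\label{adm}
e_n\leq K^2\delta_*\ \Longrightarrow\ D_n\geq K^2\delta_*/r.
\end{equation}
Let $\eta'>0$ be small in terms of all the previous constants, including $S_0$. Until the end of this section, $\delta_*$ is admissible for $r$, and both $\delta_*$ and $r/\delta_*$ are small in terms of all these constants. Since $Q$ is large, $\kappa<1/2$ and $\kappa Q\geq2$. Let $j_0\geq1$ be the largest integer such that
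\[(\kappa Q)^{j_0}\leq\eta'\delta_*/r.\]

\begin{defi}
A parameter $t\in\Delta$ is \emph{good up to time $n$} if the orbit of every $w\in V_{g_t}$ satisfies
\begin{equation}\label{rule}
R_{k_*+j}\leq rQ^{-5j}
\end{equation}
for all $j\geq j_0$ such that $n_{k_*+j}\leq n$. It is \emph{good} if this holds for all $n$.
\end{defi}

No condition is needed for $k\leq k_*$, because the orbit can then be compared with that of $f$.

\begin{lm}\label{start}
Consider the orbit of $w(t)$. Let $k\leq k_*$ and $n:=n_k<\infty$. Assume that $g=g_t$ satisfies $(H_{n-1})$.
\begin{enumerate}
\item If $k=k_*$, then $R_k\leq r$.
\item If $k<k_*$ and $k\in J_n$, then $D_n^{-1}\lesssim r/\delta_{k+1}+|(f^n)'(v)|^{-1}$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Let $\varphi$ be given by Lemma \ref{entry} with $\delta=\delta_*$. If $R_k>r$, then $r/\rho\lesssim(Q/K)^{1/\ell}$. By \eqref{allsum}, Lemma \ref{perturb} applies with $q=n-m$ and $\lambda'=0$. By \eqref{lipV}, $v\in\varphi(\D_{1/4})$. For $q\leq i\leq n$, the maps $f^i\circ\varphi$ and $g^i\circ\varphi\circ h_0$ are $Cr$-close on $\D_{1/2}$. Hence the $f$-orbit of $v$ satisfies $e_n\leq2K\delta_*$. Moreover, Cauchy's inequality gives $|(f^n)'(v)|\lesssim K\delta_*/\rho\leq K\delta_*/r$. This contradicts \eqref{adm}.

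(2) Let $\varphi$ be a Riemann map of $W_n(e_n)$ with $\varphi(0)=w(t)$, and let $q=n$. Then $\rho\asymp e_n/D_n$ and $S\lesssim1+D_n^{-1}$. Thus $Sr/\rho\lesssim rD_n/\delta_{k+1}+r/\delta_*$. So either $D_n^{-1}\lesssim r/\delta_{k+1}$, or $v\in\varphi(\D_{1/4})$ and Lemma \ref{perturb} applies with $\lambda'=0$. In the latter case $f^n(\varphi(\D_{1/2}))\subset\D(x_n,e_n)$, whence $|(f^n)'(v)|\lesssim e_n/\rho\asymp D_n$.
\end{proof}

\begin{prop}\label{induction}
If $t$ is good up to time $n$, then $g_t$ satisfies $(H_n)$.
\end{prop}

\begin{proof}
Choose $N'$ such that $CS_0\sum_{i>N'}|(f^i)'(v)|^{-1}\leq\eta/8$ for all $v\in V_f$. Then choose $k'$ such that $n_{k'}>N'$ for the orbits of the points of $V_g$, for all $g$ close to $f$. We may assume that $k'\leq k_*$.

By induction, $(H_{n-1})$ holds. Consider the orbit of $w(t)$. None of $e_1,\dots,e_n$ vanishes, since otherwise $n_k$ would be eventually constant and $R_k/\delta_k$ would be bounded below, contrary to \eqref{rule}. So every $i\in[n_{k'},n]$ lies in an interval $[n_k,n_{k+1})$ with $k\in J_n$. We split the sum in $(H_n)$ into three parts.

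For $i<n_{k'}$, the terms decay at a uniform exponential rate, by Lemma \ref{expand}. Each of them tends to $|(f^i)'(v)|^{-1}$ as $r\to0$. By the choice of $N$, this part is at most $\eta/2$.

By Proposition \ref{levels} and Lemma \ref{start}, the part with $n_{k'}\leq i<n_{k_*}$ is at most $CS_0r/\delta_*+\eta/8\leq\eta/4$.

Finally, if $n_{k_*+j}\leq n$, the same two results give $R_{k_*+j}\leq\kappa^jr$. Using \eqref{rule} for $j\geq j_0$, we bound the part with $i\geq n_{k_*}$ by
\[CS_0Q\,\frac r{\delta_*}\Big(\sum_{j<j_0}(\kappa Q)^j+\sum_{j\geq j_0}Q^{-4j}\Big)\leq2CS_0Q\eta'\leq\eta/4.\qedhere\]
\end{proof}

\subsection{The area of the excluded set}
Fix one of the $2d-2$ functions $w(t)$, and write $n_k(t)$ and $R_k(t)$ for the quantities attached to its orbit. Let $E(k,R)$ be the set of $t\in\Delta$ such that $R/2<R_k(t)\leq R$ and $g_t$ satisfies $(H_{n_k(t)-1})$.

\begin{lm}\label{sparse}
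If $k\geq k_*$ and $R\leq\delta_k/K$, then the part of $E(k,R)$ lying in a disc of radius $R$ is covered by $C$ discs of radius $C\kappa R$.
\end{lm}

\begin{proof}
Call this part $E$, and choose $t\in E$ with $n:=n_k(t)$ minimal. Since $\delta_*$ is small, $n\geq N+m$. Let $\delta:=\delta_k$, and let $\varphi$, $b$ and $u$ be given by Lemma \ref{entry} for $g_t$. Thus $M(u)=Q\delta$, $R\asymp\rho u$ and $u\lesssim(Q/K)^{1/\ell}$.

Let $t'\in E$. By \eqref{allsum}, Lemmas \ref{perturb} and \ref{transfer} apply with $q=n-m$. They give $|h_{\lambda'}-\mathrm{id}|\lesssim u$ and $|\zeta(t')|\lesssim u$. As $CR\leq\delta$, the sets $V_{g_t}$ and $V_{g_{t'}}$ are $\delta$-close, and
\begin{equation}\label{freeze}
\dist\big(g_{t'}^n\circ\varphi,\ b\circ h_{\lambda'}\big)\leq\delta\quad\text{on }\D_{1/2}.
\end{equation}
In particular, $g_{t'}^n(w(t'))$ is within $M(Cu)+3\delta\leq C_1Q\delta$ of $V_{g_{t'}}$, where $C_1$ depends only on $f$.

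We claim that $n':=n_k(t')$ equals $n$. Assume that $n'>n$, and let $W'$ be the set $W_{n'}(K\delta)$ for the orbit of $w(t')$. Proposition \ref{bc}, applied at scale $C_1Q\delta$ to the orbit of $g_{t'}^n(w(t'))$, gives
\[\diam g_{t'}^n(W')\leq C_1Q\delta.\]
On the other hand, by Lemma \ref{entry}, $W'$ contains a disc of center $w(t')$ and radius $\asymp(K/Q)^{1/\ell}R$. Let $A$ be a large constant depending only on $f$. As $K/Q$ is large, $Au\leq1/2$ and $W'\supset\varphi(\D_{Au})$. Moreover $h_{\lambda'}(\D_{Au})\supset\D_{Au/2}$. So \eqref{freeze} yields
\[\diam g_{t'}^n(W')\geq M(Au/2)-2\delta\gtrsim AQ\delta.\]
This contradiction proves the claim.

Consequently, $b(\zeta(t'))$ is within $3\delta=3M(u)/Q$ of $V_{g_t}$. By Lemma \ref{blaschke}, $\zeta(E)$ is covered by $C$ discs of radius $CQ^{-1/\ell}u$. We conclude with the last assertion of Lemma \ref{transfer}.
\end{proof}

\begin{prop}\label{area}
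Let $\varepsilon>0$. If $Q$ is large enough, the parameters of $\Delta$ which are not good have outer area at most $C_\varepsilon r^2(r/\delta_*)^{\frac2{\ell-1}-\varepsilon}$. Here $C_\varepsilon$ does not depend on $r$, $\delta_*$ or $\lambda_0$.
\end{prop}

\begin{proof}
Assume that $t$ is not good. Among the pairs $(w,j)$ which violate \eqref{rule}, choose one with $n:=n_{k_*+j}$ minimal, and then with $j$ minimal. By Proposition \ref{induction}, $g_t$ satisfies $(H_{n-1})$. The ratio $R_{k_*+i}/\delta_{k_*+i}$ is at most $\eta'$ for $i<j$, hence at most $Q\eta'\leq1/(2K)$ for $i\leq j$.

Let $a_i\in\{r,r/2,r/4,\dots\}$ be such that $a_i/2<R_{k_*+i}\leq a_i$. Then
\[t\in\bigcap_{i=0}^jE(k_*+i,a_i),\qquad a_i\leq\delta_{k_*+i}/K,\qquad a_{i+1}<2\kappa a_i<a_i,\qquad a_j>rQ^{-5j}.\]
The $a_i$ are $j+1$ distinct elements of a set with at most $5(j+1)\log_2Q$ elements. So there are at most $(C\log Q)^{j+1}$ such sequences.

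Fix one of them, and cover $\D_r$ by $C(r/a_0)^2$ discs of radius $a_0$. By Lemma \ref{sparse}, the part of the above intersection lying in a disc of radius $a_i$ is covered by $C$ discs of radius $C\kappa a_i$. If $i<j$, it is therefore covered by $C(\kappa a_i/a_{i+1})^2$ discs of radius $a_{i+1}$. Each step multiplies the total area of the covering by at most $C\kappa^2$. Summing over $w$, $j$ and the sequences, we bound the excluded area by
\[Cr^2\sum_{j\geq j_0}(C\kappa^2\log Q)^{j+1}\lesssim r^2(C\kappa^2\log Q)^{j_0}.\]
Since $\kappa\asymp Q^{-1/\ell}$, we have
\[\frac{-\log(C\kappa^2\log Q)}{\log(\kappa Q)}\longrightarrow\frac{2/\ell}{1-1/\ell}=\frac2{\ell-1}\quad\text{as }Q\to\infty.\]
The result follows, because $(\kappa Q)^{j_0+1}>\eta'\delta_*/r$.
\end{proof}

\section{A criterion for strong bifurcation}\label{seccrit}

\subsection{Approximation by Misiurewicz maps}

\begin{prop}\label{support}
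Assume that $g$ satisfies $(H_n)$ for all $n$, and that $R_k=O(\delta_k^5)$ along the orbit of every $w\in V_g$. Assume also that the critical points of $g$ are simple and terminal, and that $g$ is not a flexible Latt\`es map. Then $g\in\cS$.
\end{prop}

\begin{proof}
In this proof, the constants in $O(\cdot)$ may depend on $g$ and on all the previous choices. Let $k$ be large and $\delta:=\delta_k$. By Proposition \ref{levels} and (c), every orbit with $e_i>\delta/2$ for all $i\geq1$ satisfies
\begin{equation}\label{Hbound}
\sum_{i\geq0}D_i^{-1}\leq H,
\end{equation}
where $H$ is a constant multiple of $\delta^{-1}$. So $D_i\to\infty$ along every orbit which stays away from $V_g$. The same holds along the orbits of the points of $V_g$, by \eqref{allsum}. Hence all cycles of $g$ are repelling and $g$ has no rotation domain. Thus $\J_g=\p^1$, and $g$ is summable.

We now center the chart $\lambda\mapsto f_\lambda$ at $g$ and follow the $2d-2$ points $w=w(c)$ holomorphically. Proposition \ref{trans}, applied to $g$, shows that the forms
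\[\tilde\tau_w:=dw+\sum_{i\geq1}\big(Dg^i(w)\big)^{-1}\partial_\lambda f(g^{i-1}(w))\]
are linearly independent, since they are non-zero multiples of the forms $\tau_c$ of $g$.

\medskip\noindent\emph{First step: for $w'\in V_g$, the circle $\partial\D(w',\delta)$ contains a point whose orbit satisfies $e_i\geq\delta$ for all $i\geq1$.}
We follow the construction of nice sets in \cite{RL}. We may assume that distinct points of $V_g$ are more than $5\delta$ apart. Let $O_n$ be the open set of points whose orbit satisfies $e_i<\delta$ for some $1\leq i\leq n$. We show by induction that a component of $O_n$ which comes within $\delta$ of $V_g$ has diameter at most $\delta/2$. The circle is then contained in no $O_n$, and we conclude by compactness.

Assume that this holds for $n-1$, with $O_0=\emptyset$. If a component of $O_n$ meets $O_1$, its image is a connected subset of $O_{n-1}\cup\bigcup_w\D(w,\delta)$ which meets some $\D(w,\delta)$. So this image lies in $\D(w,2\delta)$, and the component lies in $U$.

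Now let $Z$ be any component of $O_n$, and let $i$ be minimal such that $g^i(Z)$ meets $O_1$. Then $g^i(Z)\subset O_n$. So $g^i(Z)\subset U$ and $g^{i+1}(Z)\subset\D(w,2\delta)$ for some $w\in V_g$. If $Z$ comes within $\delta$ of $V_g$, Proposition \ref{bc} gives $\diam Z\leq\delta/2$.

\medskip\noindent\emph{Second step: for $w\in V_g$, there is a point $p$ whose orbit satisfies $e_i>\delta/2$ for all $i\geq1$, with $\dist(p,w)=O(\delta^5)$ and}
\begin{equation}\label{conv}
\sum_{i\geq1}\big(Dg^i(p)\big)^{-1}\partial_\lambda f(g^{i-1}(p))=\tilde\tau_w-dw+o(1)\quad\text{as }k\to\infty.
\end{equation}
Consider the orbit of $w$ and let $n:=n_k$. If $n=\infty$, take $p=w$. Otherwise $x_n$ is within $\delta$ of some $w'\in V_g$. We take $p\in W_n(Q\delta)$ such that $g^n(p)$ is the point given by the first step. Then $\dist(p,w)\leq R_k$, and the orbit of $p$ satisfies $e_i\geq\delta$ for $i\geq n$.

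Assume that it satisfies $e_i\leq\delta/2$ for some $i<n$. Proposition \ref{bc} then gives $\diam g^i(W_n(Q\delta))\leq\delta/2$. By (b), the orbit of $w$ satisfies $e_i\leq\delta$, which is absurd.

Let $q:=n-m$. By Lemma \ref{entry}, $|(g^i)'(p)|\asymp|(g^i)'(w)|$ for $i\leq q$, and $|(g^q)'(p)|\gtrsim\delta/R_k$. By \eqref{Hbound}, the terms with $i>q$ in \eqref{conv} add up to $O(HR_k/\delta)=O(\delta^3)$. Dominated convergence then gives \eqref{conv}.

\medskip\noindent\emph{Third step: the motion of $p$.}
Let $p_i:=g^i(p)$. In charts centered at the points $p_i$ and obtained by rotations, $f_\lambda$ reads $z\mapsto a_iz+F_i(\lambda,z)$. Here $F_i=O(\|\lambda\|+|z|^2)$ and $\partial_zF_i=O(\|\lambda\|+|z|)$, uniformly in $i$. By \eqref{Hbound}, applied to each $p_i$, the map
\[(z_i)_i\longmapsto\Big(-\sum_{j\geq i}(a_i\cdots a_j)^{-1}F_j(\lambda,z_j)\Big)_i\]
is a contraction of a ball of radius $\asymp H^{-1}$ in the space of bounded sequences, provided that $\|\lambda\|\leq H^{-2}/C$.

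Its fixed point is holomorphic in $\lambda$ and has norm $O(H\|\lambda\|)$. It represents the $f_\lambda$-orbit of a point $p(\lambda)$, with $p(0)=p$. The differential of $p(\lambda)$ at $0$ is the opposite of the series in \eqref{conv}. By Cauchy's inequalities, the remainder in the first order expansion of $p(\lambda)$ is $O(H^3\|\lambda\|^2)$.

The numbers $t_i:=\sum_{j\geq0}|(g^j)'(p_i)|^{-1}\in[1,H]$ satisfy $t_i=1+t_{i+1}/|a_i|$. Hence $|a_i|\geq1/H$ and $|a_i|t_i/t_{i+1}\geq1+1/H$. For $\|\lambda\|\leq\delta^4$, the derivatives of $f_\lambda$ along the orbit of $p(\lambda)$ are $a_i(1+O(\delta^2))$. As $\delta^2=o(1/H)$, the closure of this orbit is a hyperbolic set of $f_\lambda$.

\medskip\noindent\emph{Conclusion.}
Let $\chi(\lambda)\in\C^{2d-2}$ have the coordinates $w(\lambda)-p(\lambda)$, one for each critical point, computed in fixed charts. By the two previous steps, as $k\to\infty$, the map $x\mapsto\delta^{-4}\chi(\delta^4x)$ converges uniformly on the unit ball to the surjective linear map $(\tilde\tau_w)_w$. So $\chi$ has a zero $\lambda_1$ with $\|\lambda_1\|<\delta^4$, at which it is a submersion.

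All the critical points of $f_{\lambda_1}$ fall into a hyperbolic set. For $\lambda$ near $\lambda_1$, the orbit of $p(\lambda)$ stays uniformly close to that of $p(\lambda_1)$. By expansivity, $p(\lambda)$ is therefore the dynamical holomorphic motion of $p(\lambda_1)$. Theorem \ref{crit} gives $f_{\lambda_1}\in\cS$. As $\cS$ is closed, letting $k\to\infty$ we obtain $g\in\cS$.
\end{proof}

\subsection{The upper bounds in Theorem \ref{density}}
Consider the flexible Latt\`es maps and the maps with a multiple or non-terminal critical point. They lie in a countable union of proper algebraic subsets of $\rat_d$, which has zero volume. Outside this set, good parameters belong to $\cS$, by Propositions \ref{induction} and \ref{support}. Fix a small $\varepsilon>0$. Proposition \ref{area} and Fubini's theorem give
\[\vartheta_f(r)\leq C_\varepsilon(r/\delta_*)^{\frac2{\ell-1}-\varepsilon}\]
whenever $\delta_*$ is admissible for $r$, and $\delta_*$ and $r/\delta_*$ are small. It remains to choose $\delta_*$.

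Along the $f$-orbit of $v\in V_f$, we have $e_n>0$ and $D_n\to\infty$. So, for every fixed $A$, a level $\delta_*\in[Ar,AQr]$ is admissible when $r$ is small. This proves item (1), and Corollary \ref{hyp} follows because $\cS$ is closed.

Assume now that $f$ is Collet--Eckmann. Since $e_n\gtrsim|f'(x_{n-1})|^\ell\geq(C^{-n}D_n)^\ell$, the sequence $e_n$ decays at most exponentially. So there are $\beta,a>0$ such that $D_n\geq a\,e_n^{-\beta}$ for all $n$. Then \eqref{adm} holds as soon as $\delta_*^{1+\beta}/r$ is smaller than some positive constant. We may thus take $r/\delta_*$ of the order of $r^{\beta/(1+\beta)}$, which proves item (2).

If $f$ is moreover slowly recurrent, then $\beta$ can be taken arbitrarily large. This gives the upper bound in item (3).\qed

\section{Optimality of the exponent}\label{seclow}

Let $f$ be Collet--Eckmann and slowly recurrent. Maps with an attracting cycle are not in $\cS$. So the lower bound in Theorem \ref{density} follows from Fubini's theorem and the next result.

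\begin{prop}
Let $\varepsilon>0$ be small. For $r$ small enough and every $\lambda_0\perp\nu$ with $\|\lambda_0\|\leq r$, the disc $\D_{2r}$ contains a disc of radius $r^{1+\frac1{\ell-1}+C\varepsilon}$ on which $g_t$ has an attracting cycle.
\end{prop}

\begin{proof}
Choose $\hat c\in C(f)$ at which $f^{m(\hat c)}$ has local degree $\ell$, and let $v:=f^{m(\hat c)}(\hat c)$. Fix $i$ such that $f^{-i}(\hat c)$ contains three distinct points. There is a disc $\Delta\subset\D_r$ of radius $\asymp r$ on which the critical points of $g_t$ and their $i$-th preimages are holomorphic. Let $c(t)$ be a critical point close to $\hat c$. Let $y_1(t),y_2(t),y_3(t)\in g_t^{-i}(c(t))$ be close to the three points above. Set $w(t):=w(c(t))$ and $\xi_n(t):=g_t^n(w(t))$.

We first make $c(t)$ periodic. Let $n$ be minimal such that $|(f^n)'(v)|\geq r^{\varepsilon-1}$. Then $n\lesssim\log(1/r)$. Up to time $n$, the orbit of $v$ therefore stays at distance $r^{o(1)}$ from $C(f)$. Let $\rho:=r^{1-\varepsilon/2}$. We have
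\[\sum_{k<n}\frac{\rho\,|(f^k)'(v)|}{\dist(f^k(v),C(f))}\leq r^{\varepsilon/2-o(1)},\]
so $f^n$ is univalent with bounded distortion on $\D(v,\rho)$. Let $\Delta'$ be the disc of radius $r^{1+\varepsilon}$ concentric with $\Delta$. By Lemma \ref{transfer} with $\lambda=0$, the set $\xi_n(\Delta')$ contains a disc of radius $\asymp r^{2\varepsilon}$.

Collet--Eckmann maps have the exponential shrinking property \cite{PRS}: for some $s_1>0$ and $\theta<1$, the components of $f^{-j}(\D(x,s_1))$ have diameter at most $\theta^j$, for all $x\in\J_f$ and $j\geq1$. Hence $\diam f^j(\xi_n(\Delta'))\geq s_1$ for some $j\lesssim\varepsilon\log(1/r)$. The distance between $g_t^j$ and $f^j$ is at most $C^jr=o(1)$, so $\diam\xi_{n+j}(\Delta')\geq s_1/2$.

The hyperbolic diameter of $\Delta'$ in $\Delta$ tends to $0$ with $r$. By Montel's theorem, $\xi_{n+j}$ cannot avoid $y_1$, $y_2$ and $y_3$ on $\Delta$. So there is $t_1\in\Delta$ such that $g_{t_1}^p(w(t_1))=c$, where $c:=c(t_1)$ and $p:=n+j+i$.

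We now perturb this cycle. By Lemma \ref{perturb} and Cauchy's inequalities, $(t,z)\mapsto g_t^n(z)$ is $r^{-1}$-Lipschitz on $\D_{2r}\times\D(v,Cr)$. Hence $(t,z)\mapsto g_t^p(z)$ is $a$-Lipschitz there, with $a:=r^{-1-C\varepsilon}$.

Let $\sigma:=r^{1/(\ell-1)}$. In charts, $(g_{t_1}^{m(c)})'=(f^{m(c)})'+O(r)$, and $(f^{m(c)})'$ has a zero of order $\ell-1$ at $\hat c$. It follows that $\dist(c,\hat c)\lesssim\sigma$ and that $|(g_{t_1}^{m(c)})'|\lesssim r$ on $\D(c,2\sigma)$. Since this derivative vanishes at $c$, we get, for $s\leq\sigma$ and $z\in\D(c,s)$,
\[\dist\big(g_t^{p+m(c)}(z),c\big)\lesssim a\big(rs^2/\sigma+|t-t_1|\big).\]
Take $s:=\sigma/(Car)$. For $|t-t_1|\leq s/(Ca)$, this iterate maps $\D(c,s)$ into $\D(c,s/2)$, so it has an attracting fixed point. Finally, $s/a\asymp\sigma r^{1+2C\varepsilon}$.
\end{proof}

\section{Typical maps for the bifurcation measure}\label{sectyp}

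The measure $\mu_\bif$ has continuous potentials, so it gives no mass to proper analytic sets. In particular, almost every map has simple and terminal critical points. Moreover, we may work in a ball $\Lambda\subset\C^{2d-2}$ which is a chart of $\mathcal M_d$ and parametrizes a family $(f_\lambda)$ with marked critical points.

By Theorem \ref{crit}, $\mu_\bif$ is a multiple of $\mu:=T_1\wedge S$, where $S:=T_2\wedge\dots\wedge T_{2d-2}$. By symmetry, it suffices to study $\xi_n(\lambda):=f_\lambda^n(c_1(\lambda))$. We fix a ball $\Lambda'\Subset\Lambda$, on which the constants may now depend.

Let $\omega$ be the Fubini--Study form of mass $1$, and let $\mu_\lambda$ be the maximal entropy measure of $f_\lambda$. The Green function provides a continuous function $G$ on $\Lambda\times\p^1$ such that, for all $n$,
\begin{equation}\label{green}
d^nT_1=\xi_n^*\omega+dd^c\big(G(\lambda,\xi_n(\lambda))\big),\qquad d^n\mu_\lambda=(f_\lambda^n)^*\omega+dd^c_z\big(G(\lambda,f_\lambda^n(z))\big).
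\end{equation}
In particular, $\xi_n^*\omega\wedge S$ has mass $\lesssim d^n$ in $\Lambda'$.

\subsection{Equidistribution of the critical orbits}
See \cite{DT} for mixing estimates of a related nature.

\begin{lm}\label{equi}
There is $\theta<1$ such that, for every smooth real function $\psi$ with compact support in $\Lambda'\times\p^1$,
\[\Big|\int\psi(\lambda,\xi_n(\lambda))\,d\mu(\lambda)-\iint\psi(\lambda,z)\,d\mu_\lambda(z)\,d\mu(\lambda)\Big|\lesssim\theta^n\|\psi\|_{C^3}.\]
\end{lm}

\begin{proof}
Assume that $\|\psi\|_{C^3}=1$, and let $j\geq1$. Set $\gamma(\lambda):=(\lambda,\xi_n(\lambda))$, $F_j(\lambda,z):=f_\lambda^j(z)$ and $\Psi:=d^{-j}\psi\,F_j^*\omega$. Then $\|\Psi\|_{C^3}\leq C^j$. Let $\beta$ be the Euclidean K\"ahler form of $\Lambda$. Since $\pm dd^c(\psi\circ\gamma)\lesssim\beta+\xi_n^*\omega$, formula \eqref{green} at time $n+j$ and an integration by parts give
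\[\int\psi\circ\gamma\,d\mu=d^{-n}\int\gamma^*\Psi\wedge S+O(d^{-j}).\]

Let $a(\lambda)$ be the integral of $\Psi$ on $\{\lambda\}\times\p^1$. On this fiber, write $\Psi=a\omega+dd^c_zu$, where $u$ has mean zero. By elliptic regularity, the $C^2$ norms of $a$ and $u$ in all variables are at most $C^j$. The form $\Omega:=\Psi-a\omega-dd^cu$ has compact support and vanishes on the fibers. Hence
\[\pm\Omega\leq C^j\big(d^{n/2}\beta+d^{-n/2}\omega\big),\quad\text{and}\quad d^{-n}\int\gamma^*\Omega\wedge S=O(C^jd^{-n/2}).\]
As $S$ is closed, $\int\gamma^*(dd^cu)\wedge S=0$. Finally, \eqref{green} gives
\[d^{-n}\int a\,\xi_n^*\omega\wedge S=\int a\,d\mu+O(C^jd^{-n}),\qquad a(\lambda)=\int\psi(\lambda,\cdot)\,d\mu_\lambda+O(d^{-j}).\]
The total error is $O(d^{-j}+C^jd^{-n/2})$. We conclude by taking $j=\lceil\epsilon n\rceil$ with $\epsilon$ small.
\end{proof}

\begin{lm}\label{fiber}
There is $\alpha>0$ such that $\mu_\lambda\{|(f_\lambda^k)'|\leq A\}\lesssim(A^2d^{-k})^\alpha$ for all $\lambda\in\Lambda'$, $k\geq1$ and $A>0$.
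\end{lm}

\begin{proof}
We may assume that $A^2\leq d^k$. The function $v:=\log(|(f_\lambda^k)'|/A)$ satisfies $dd^cv\geq-2(f_\lambda^k)^*\omega$, and so do $\max(v,0)$ and $\max(v,1)$. Let $\psi:=\max(v,1)-\max(v,0)$. Then $dd^c\psi$ has total variation $\lesssim d^k$. Moreover, $\psi$ takes values in $[0,1]$, equals $1$ on $\{v\leq0\}$ and vanishes on $\{v\geq1\}$.

Let $\Gamma\geq2$ be a bound for $|f_\lambda'|$. By \eqref{green} at time $k+j$,
\[\int\psi\,d\mu_\lambda\leq d^{-k-j}\int\psi\,|(f_\lambda^{k+j})'|^2\omega+Cd^{-j}\lesssim d^{-j}\big(\Gamma^{2j}A^2d^{-k}+1\big).\]
It remains to take the largest $j$ such that $\Gamma^{2j}A^2d^{-k}\leq1$.
\end{proof}

\subsection{Proof of Theorems \ref{typical} and \ref{main}}
Let $\Lambda''\Subset\Lambda'$. We apply Lemma \ref{equi} to $\psi=\chi_1(\lambda)\,\chi_2(A^{-2}|(f_\lambda^k)'(z)|^2)$, where $\chi_1$ and $\chi_2$ are cut-off functions equal to $1$ on $\Lambda''$ and on $[0,1]$ respectively. With Lemma \ref{fiber}, this gives
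\[\mu\big\{\lambda\in\Lambda'':|(f_\lambda^k)'(\xi_n(\lambda))|\leq A\big\}\lesssim(A^2d^{-k})^\alpha+\theta^nC^k\max(1,A^{-6}).\]
The right-hand side is summable along $(n,k,A)=(n,1,e^{-\sqrt n})$, and along $(n,k,A)=(i^2,2i+1,d^{(2i+1)/4})$. By the Borel--Cantelli lemma, for almost every $\lambda$ and for all large $n$ and $i$,
\[|f_\lambda'(\xi_n(\lambda))|>e^{-\sqrt n}\quad\text{and}\quad|(f_\lambda^{2i+1})'(\xi_{i^2}(\lambda))|>d^{(2i+1)/4}.\]

The first inequality gives slow recurrence. Since $c_1(\lambda)$ is terminal, the second one gives exponential growth of the derivative along the critical orbit at the times $i^2$. As $|f_\lambda'|$ is bounded and the gaps $2i+1$ are $o(i^2)$, this growth holds at all times.

Thus, for almost every $\lambda$, the derivative grows exponentially along all critical orbits. Such a map has no attracting or parabolic basin, and it has no rotation domain by \cite{GS}. So its Julia set is $\p^1$. This proves Theorem \ref{typical}. Theorem \ref{main} now follows from item (3) of Theorem \ref{density}, with $\ell=2$.\qed

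\end{document}
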